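# The Plateau problem at infinity: non-collinear flux in genus zero, coplanar flux in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $r\ge3$ vectors of $\mathbb R^3$ with sum zero are the fluxes of an Alexandrov-embedded minimal $r$-noid if and only if they are nonzero and not all parallel. The surface can be taken of genus zero, and for almost all data there are exactly $(r-2)!$ such surfaces of genus zero. If the vectors are also coplanar, there is a solution of every genus.

## 1. Introduction

An *$r$-noid* is a complete, connected, orientable minimal immersion $X:M=\overline M\setminus\{p_1,\dots,p_r\}\to\mathbb R^3$ with finite total curvature and $r$ embedded ends. We write $X=\operatorname{Re}\int\Phi$, where $\Phi$ is a meromorphic $\mathbb C^3$-valued form with $\Phi\cdot\Phi=0$ and double poles at the $p_j$. In suitable coordinates an end is a graph $x_3=c\log|x|+O(1)$, and its *flux* is $2\pi c\,e_3$. The fluxes $v=(v_1,\dots,v_r)$ are *balanced*: $\sum v_j=0$. The *Plateau problem at infinity* asks for an $r$-noid with prescribed genus and prescribed balanced flux.

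An $r$-noid is *Alexandrov-embedded* (AE) if $\overline M$ bounds a compact 3-manifold $\overline W$ and $X$ extends to a proper local diffeomorphism $f:W=\overline W\setminus\{p_1,\dots,p_r\}\to\mathbb R^3$. An *immersed polygonal disc* is a compact flat disc with polygonal boundary, together with an orientation-preserving local isometry to the plane. Ends and sides are labelled. Surfaces and discs are counted up to translation.

### Previous results

Kato, Umehara and Yamada [KUY1, KUY2] solved the problem in genus zero for almost all data. For general $r$ their exceptional set is not explicit, and their result does not address Alexandrov embeddedness.

Cosín and Ros [CR] treated horizontal flux. We use the following results of theirs; see also [M1, §4].

* **(CR1)** An AE $r$-noid with $r\ge2$ has no planar end. An $r$-noid with nonzero horizontal fluxes is AE if and only if it is *strongly symmetric* about a horizontal plane, say $x_3=0$. This means that reflection in the plane is induced by an isometric involution of $M$ with fixed set $\{x_3=0\}$, and that the third component of a unit normal has the sign of $x_3$.
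* **(CR2)** The AE $r$-noids of genus zero with horizontal flux $v$ correspond bijectively to the immersed polygonal discs whose sides, in some cyclic order, are the vectors $v_j/2$.
* **(CR3)** On these genus-zero surfaces, every bounded Jacobi field comes from a translation.

Mazet [M1] reproved the existence part of (CR2) by solving a Dirichlet problem. He then obtained a surface of genus one for every immersed polygonal disc [M2]. Other existence results in positive genus, such as [BR, KM], concern special flux data. I know of no general existence theorem in genus $g\ge2$.

### New results

For $I\subset\{1,\dots,r\}$ put $v_I=\sum_{i\in I}v_i$, and let
$$\mathcal R(v)=\{(I,j):v_I\times v_j=0\}.$$
Call $v$ *nonresonant* if $(I,j)\in\mathcal R(v)$ only when $I$ or its complement is $\emptyset$ or $\{j\}$.

**Theorem 1.** *Let $r\ge3$ and let $v_1,\dots,v_r\in\mathbb R^3$ be balanced. The following are equivalent.*

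1. *$v$ is the flux of an AE $r$-noid.*
2. *$v$ is the flux of an AE $r$-noid of genus zero.*
3. *The $v_j$ are nonzero and not all parallel.*

*In this case there are finitely many AE $r$-noids of genus zero with flux $v$. Let $\pi$ be any orthogonal projection onto a plane with $\mathcal R(\pi v)=\mathcal R(v)$; almost every projection qualifies. The number of these $r$-noids, counted with the multiplicity defined in §2.4, equals the number of immersed polygonal discs with sides $\pi v_1,\dots,\pi v_r$ in some cyclic order.*

*For nonresonant $v$ this number is $(r-2)!$. For almost every $v$ all multiplicities equal one.*

**Theorem 2.** *Let $P$ be an immersed polygonal disc in the horizontal plane, with sides $v_1/2,\dots,v_r/2$. For every $g\ge0$ there is an AE $r$-noid of genus $g$ with flux $v$.*

*In particular, the Plateau problem at infinity is solvable in every genus for all balanced nonzero vectors spanning a plane.*

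The last sentence follows by ordering the vectors so that they form a convex polygon. It covers all non-collinear data with three ends. The problem remains open for non-coplanar flux in positive genus. We do not treat surfaces that are not AE.

### Methods and credits

Theorem 1 follows by flattening $v$ linearly onto a plane. This preserves $\mathcal R(v)$, and we show that AE surfaces of genus zero cannot degenerate while $\mathcal R(v)$ is constant. The residue identity in that proof is of the same kind as the obstructions in [KUY1] and the balancing conditions in [T1]. The purely planar count of $(r-2)!$ flat discs is, as far as I recall, due to T. Budd; it is reproved here.

For Theorem 2 we represent handles by conical singularities of a maximal graph, as in [M2, MT]. We compute the degree of the $2g$-dimensional period map by lifting one singularity until it disappears. The conformal coordinate in Lemma 7 is classical [O], and its use around a convex hole is related to [T2].

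## 2. Genus zero

Give $W$ the flat metric pulled back by $f$, which is complete. Orient an AE surface by the unit normal $\nu$ pointing into $W$. Call an embedded end *positive* if its flux is a positive multiple of its limit normal.

### 2.1 Ends of limits

**Lemma 1.** *Let $X_n=\operatorname{Re}\int\Phi_n$ be AE $r$-noids of genus zero. Suppose that $\Phi_n$ converges, locally uniformly off a finite subset of the sphere, to a rational form $\Phi\ne0$ with nonconstant Gauss map. Then every pole of $\Phi$ is a positive embedded end of the possibly branched surface $X=\operatorname{Re}\int\Phi$.*

*Proof.* Choose the constants of integration so that $X_n\to X$. The form $\Phi$ is null and has real residues, so a pole has order $m+1\ge2$. Rotate so that the limit normal there is $e_3$.

For large $R$, the end meets the vertical cylinder of radius $R$ transversally. The intersection is the image of a Jordan curve $\Gamma$ around the pole, and it projects as an $m$-fold covering of the circle. Let $\Gamma_n\subset M_n$ be the nearby curve mapped into the same cylinder.

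Since $\overline M_n$ is a sphere, $\Gamma_n$ is null-homotopic in $\overline W_n$, and hence in $W_n$. The preimage under $f_n$ of a large ball is compact and has piecewise smooth mean-convex boundary. By Meeks and Yau [MY, Theorem 1], a null-homotopic Jordan curve in such a boundary bounds an embedded least-area disc. Let $D_n$ be this disc for $\Gamma_n$. It is stable, even if it lies in $\partial W_n$, because one-sided variations suffice to test stability.

The function $x_1^2+x_2^2$ is subharmonic on $D_n$. By boundary regularity and the Hopf lemma, $f_n(D_n)$ lies in the solid cylinder, has no boundary branch point, and meets the cylinder transversally. Its tangent planes along the boundary are therefore not vertical. So the third component of a unit normal is a Jacobi field that is positive on $\partial D_n$. By stability it is positive on $D_n$.

Vertical projection is thus a covering of the round disc by $D_n$. Hence $m=1$, and $f_n(D_n)$ is the graph of a function $\psi_n$. The boundary values converge smoothly, so $\psi_n$ converges in $C^1$ to a solution $\psi$ of the minimal surface equation.

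Write the end of $X$ as the graph of a function $\chi$. Near $\Gamma_n$, the manifold $W_n$ lies above $M_n$. In the limit we get $\psi=\chi$ and $\partial_\rho\psi\le\partial_\rho\chi$ on the circle, where $\rho=|x|$. Therefore
$$\oint\frac{\partial_\rho\chi}{\sqrt{1+|\nabla\chi|^2}}\ \ge\ \oint\frac{\partial_\rho\psi}{\sqrt{1+|\nabla\psi|^2}}=0 .$$
The left side is the vertical flux of the end. If equality held, $\psi$ and $\chi$ would have the same Cauchy data and would form an entire minimal graph. By Bernstein's theorem $X$ would be flat, a contradiction. ∎

Applied to a constant sequence, the lemma shows that all ends of an AE $r$-noid of genus zero with $r\ge2$ are positive.

### 2.2 A holomorphic system

Let $v$ be balanced with nonzero entries. Choose null vectors $A_j\ne0$ orthogonal to $v_j$ so that an end with leading coefficient $A_j$ has limit normal $v_j/|v_j|$. Each $A_j$ is unique up to a scalar, and locally it can be chosen real-analytically in $v$.

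Fix $p_1=0$, $p_2=1$, $p_r=\infty$. Let $\mathcal U\subset\mathbb C^{2r-3}$ be the open set of $\xi=(p_3,\dots,p_{r-1},\tau_1,\dots,\tau_r)$ with distinct $p_j$ and nonzero $\tau_j$. Put
$$\Phi=\Big[\tau_rA_r+\sum_{j<r}\Big(\frac{\tau_jA_j}{(z-p_j)^2}-\frac{v_j}{2\pi(z-p_j)}\Big)\Big]dz.\tag{1}$$
Since $A_j\cdot A_j=A_j\cdot v_j=0$, the quadratic differential $\Phi\cdot\Phi$ has at most double poles. It therefore equals $\prod_{j<r}(z-p_j)^{-2}dz^2$ times a polynomial of degree at most $2r-4$. The coefficients of this polynomial define a holomorphic map
$$H_v:\mathcal U\to\mathbb C^{2r-3}.$$
Its zeros are the possibly branched $r$-noids of genus zero with flux $v$ and positive ends. Let $\mathcal A(v)$ be the set of zeros that are unbranched and AE. By Lemma 1, it is the set of all AE $r$-noids of genus zero with flux $v$.

**Lemma 2.** *Suppose $(v^n,\xi_n)\to(v,\xi)$, where all $v_j\ne0$, $\xi\in\mathcal U$ and $H_{v^n}(\xi_n)=0$. Suppose the limit surface $X$ is unbranched. Then, for all large $n$, $X_n$ is unbranched, and it is AE if and only if $X$ is.*

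*Proof.* Identify $M_n$ with $M$ by diffeomorphisms that tend smoothly to the identity and are translations near the punctures. Put $\rho=(1+|X|^2)^{1/2}$. By (1), in the metric of $X$,
$$\sup|X_n-X|/\rho\to0,\qquad \sup|d(X_n-X)|\to0.\tag{2}$$
The ends have uniform asymptotic expansions, and the second fundamental forms are uniformly $O(\rho^{-2})$.

If $X_n$ is AE, let $c_n(x)$ be the largest $s$ such that the inward normal segment of length $s$ from $x$ is a shortest path to $\partial W_n$. We claim that $c_n\ge\delta\rho$ for large $n$, with $\delta>0$ independent of $n$. The same claim applies to $X$ if $X$ is AE.

The claim implies the lemma. The normal segments of length $\delta\rho/2$ form an embedded collar of $\partial W_n$. On this collar add $\eta(s/\delta\rho)(X-X_n)$ to $f_n$, where $\eta$ is a cutoff with $\eta(0)=1$. By (2), the result is a proper local diffeomorphism extending $X$. The converse is proved in the same way.

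*The claim on the ends.* Use coordinates in which a given end of $X_n$ has limit normal $e_3$. For $t\ge t_0$, with $t_0$ independent of $n$, the plane $x_3=t$ cuts the end transversally in an almost round curve. Let $C(t)$ be the solid region above both the end and the flat disc bounded by this curve. We show that $C(t_0)$ lifts to $W_n$, extending the given lift of the end.

Let $B$ be a very large closed ball, depending on $n$. The component of $f_n^{-1}(\mathbb R^3\setminus B)$ at our puncture meets $\partial W_n$ only in our end. Glue to it the part of $\mathbb R^3\setminus B$ below the end. This gives a connected covering of the simply connected space $\mathbb R^3\setminus B$. Hence $C(t)$ lifts for very large $t$.

Now decrease $t$. By the maximum principle, the interior of the lifted flat disc never touches $\partial W_n$. So the lift continues down to $t_0$. Outside a fixed compact subset of $M$, the inward tangent ball of radius $\delta\rho$ lies in $C(t_0)$ for a uniform $\delta$. This proves the claim there.

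*The claim on a compact set.* Suppose $c_n(x_n)\to0$ with $x_n\to x$. Curvatures are bounded, so the endpoint of the segment has a second nearest boundary point $x_n'$. We may assume $x_n'\to x'$. Then $x'\ne x$ and $X(x')=X(x)$.

Shortest paths in $W_n$ have uniformly bounded curvature, so $f_n$ is injective on intrinsic balls of a fixed radius. Thus the sheets of $X_n$ near $x$ and $x'$ are disjoint, and they touch the same small inward ball. Their limits are tangent, have opposite normals, and lie on one side of each other. By the maximum principle they coincide.

By analyticity and properness, every point of $M$ then has a partner with the same image and the opposite normal. So the set of values of $X\cdot\nu$ is symmetric about $0$. This is impossible, because $X\cdot\nu\to+\infty$ at every positive end. ∎

### 2.3 Compactness

**Proposition 3.** *Let $v$ satisfy condition 3 of Theorem 1. Suppose $v^n\to v$, $\mathcal R(v^n)=\mathcal R(v)$ and $\xi_n\in\mathcal A(v^n)$. Then a subsequence of $\xi_n$ converges to a point of $\mathcal A(v)$.*

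*Proof.* We pass to subsequences freely. For non-collinear data, $v_I=0$ if and only if $(I,j)\in\mathcal R(v)$ for all $j$. Hence $v^n_I=0$ if and only if $v_I=0$.

*Step 1: all bubbles have the same scale.* A *bubble* is a sequence of Möbius maps $\sigma_n$ such that $\nu_n\circ\sigma_n$ converges off a finite set to a nonconstant map. The rational forms $\sigma_n^*\Phi_n$ have bounded degree. So there are $\kappa_n>0$ such that $\sigma_n^*\Phi_n/\kappa_n$ converges off a finite set to a rational form $\Phi\ne0$. We may assume that the points $\sigma_n^{-1}(p_j^n)$ converge.

The form $\Phi$ has a pole, and by Lemma 1 every pole is a positive end. The flux of this end is $\lim v_I^n/\kappa_n$, where $I$ indexes the punctures that converge to it. Thus $v_I^n\ne0$, so $v_I\ne0$ and $\kappa_n$ has a positive limit. From now on we take $\kappa_n=1$.

*Step 2: the curvature is uniformly bounded.* Otherwise, rescale $X_n$ at a point of maximal curvature so that this curvature becomes one. Small geodesic discs about that point converge to a nonflat disc. Their conformal charts are univalent maps into the sphere, so they converge after Möbius normalization. This gives a bubble with $\kappa_n\to0$, contrary to Step 1.

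*Step 3: a bubble converges smoothly off its poles, and its limit is unbranched.* Suppose $q$ is not a pole of $\Phi$. A small circle around $q$ is short in $M_n$. By Step 2 it bounds a disc in $M_n$ on which $\nu_n$ is almost constant. Since the limit Gauss map is nonconstant, this disc is the side containing $q$.

So $\sigma_n^*\Phi_n$ is holomorphic on that disc and converges uniformly. Its component in a fixed, almost tangent direction is comparable to its norm and has no zero. By Hurwitz's theorem, $\Phi(q)\ne0$.

*Step 4: decomposition.* The maps $\nu_n$ are rational of degree $r-1$. By Gromov compactness for holomorphic spheres [MS, Chapter 5], there are bubbles $\sigma^1_n,\dots,\sigma_n^m$ whose limit degrees add up to $r-1$, with $(\sigma_n^a)^{-1}\sigma_n^b$ divergent for $a\ne b$.

Cut each end of each limit surface along a large coaxial cylinder, leaving compact cores $K_a$. The sets $\sigma_n^a(K_a)$ are disjoint for large $n$. Indeed, $(\sigma_n^a)^{-1}\sigma_n^b$ converges to a constant $q$ off one point $q'$. The maps $\nu_n\circ\sigma^a_n$ cannot converge uniformly near $q$, so $q$ is an end of bubble $a$ by Step 3. Likewise $q'$ is an end of bubble $b$.

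Let $U$ be a component of $\overline M_n\setminus\bigcup_a\sigma_n^a(K_a)$, with boundary curves $\Gamma_1,\dots,\Gamma_k$. If the cores are large, $\nu_n|_U$ has small area, and $\nu_n(\partial U)$ lies in small disjoint discs about the limit normals. Outside these discs the number of preimages in $U$ is constant, and therefore zero. So $\nu_n(U)$ lies in a single disc, and all ends adjacent to $U$ have the same limit normal $e$.

Project $U$, minus its punctures, onto $e^\perp$, and fill each projected curve $\Gamma_i$ with a disc. We obtain a proper local homeomorphism onto the plane, which must be a homeomorphism. Hence $U$ contains exactly one puncture $p_j$.

The flux into $U$ through $\Gamma_i$ is a subset sum $v^n_{I_i}$, and $v_j^n=\sum_iv^n_{I_i}$. By Step 1,
$$v_{I_i}=2\pi c_ie\quad\text{with }c_i>0,\qquad v_j=2\pi\Big(\sum_i c_i\Big)e .$$

*Step 5: $k=1$.* We have $(I_i,j)\in\mathcal R(v)=\mathcal R(v^n)$. So, after convergent rotations, all the fluxes of $X_n$ on $U$ are exactly vertical, and $e=e_3$. Write $\Phi_n=(\phi_1,\phi_2,\phi_3)$. The forms
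$$d\alpha=\phi_1-i\phi_2,\qquad d\beta=\phi_1+i\phi_2$$
are then exact on $U\setminus\{p_j\}$, and $d\alpha\,d\beta=-\phi_3^2$.

At an embedded end with normal $e_3$ and flux $2\pi c\,e_3$, the function $s=1/\beta$ is a local coordinate. In it, $\phi_3=(-c/s+O(1))ds$ and $d\alpha=(c^2+O(s))ds$. So $\beta\,d\alpha$ has residue $c^2$, whatever the additive constant in $\beta$.

Apply the residue theorem to $\beta\,d\alpha$ on $U$ and let $n\to\infty$. The integral over $\Gamma_i$ tends to the integral around the corresponding end of a bubble. We obtain
$$\Big(\sum_i c_i\Big)^2=\sum_i c_i^2 .$$
Since all $c_i>0$, this forces $k=1$.

Thus every $U$ is a disc with one puncture, and there is only one bubble. In its coordinate the punctures have distinct limits, each a double pole of $\Phi$. So $\xi_n$ converges in $\mathcal U$. The limit is unbranched by Step 3 and AE by Lemma 2. ∎

### 2.4 Proof of Theorem 1

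Clearly 2 implies 1.

Assume 1. By (CR1) all $v_j$ are nonzero. If they were parallel to one line, (CR1) would give a reflection symmetry for every direction orthogonal to that line. But a compact Riemann surface with $r\ge3$ punctures has only finitely many conformal or anticonformal automorphisms. So 3 holds.

Assume 3. By Lemma 2, $\mathcal A(v)$ is open in $H_v^{-1}(0)$. By Proposition 3 it is compact. A compact analytic subset of an open set in $\mathbb C^{2r-3}$ is finite. Each point of $\mathcal A(v)$ is therefore an isolated zero of $H_v$, and has a positive local degree, which we call its *multiplicity*. Let $N(v)$ be the sum of these multiplicities.

Under a small change of $v$, the zeros near $\mathcal A(v)$ have the same total multiplicity, and they are AE by Lemma 2. If $\mathcal R(v)$ is unchanged, there are no other AE zeros, by Proposition 3. Hence **$N$ is constant along every path on which $\mathcal R$ is constant.**

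*For coplanar $v$ all multiplicities are one.* Let $\dot\xi\in\ker dH_v$ at a point of $\mathcal A(v)$, and put $Y=\operatorname{Re}\int\dot\Phi$. The field $Y$ is harmonic and $\Phi\cdot\dot\Phi=0$, so $Y\cdot\nu$ is a Jacobi field. Near a finite puncture,
$$Y=-\operatorname{Re}\Big(\dot p_j\frac{\Phi}{dz}+\frac{\dot\tau_jA_j}{z-p_j}\Big)+O(1).$$
The first term is tangent to the surface, and $A_j\cdot\nu=O(|z-p_j|)$. So $Y\cdot\nu$ is bounded near $p_j$, and similarly near $\infty$.

By (CR3), after adding a constant, $Y=\operatorname{Re}\Phi(Z)$ for a complex vector field $Z$. The equation $\Phi\cdot\dot\Phi=0$ says that $Z$ is holomorphic. The expansions show that $Z$ extends to the sphere and vanishes at $0,1,\infty$. Hence $Z=0$ and $\dot\xi=0$.

*Existence and counting.* The path $(1-t)v+t\,\pi v$ has constant $\mathcal R$, because for $t<1$ it is the image of $v$ under an invertible linear map. So $N(v)=N(\pi v)$. By (CR2) and the preceding paragraph, $N(\pi v)$ is the stated number of discs. It is positive because the vectors $\pi v_j$ can be ordered into a convex polygon. This proves 2.

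*Nonresonant data.* These form the complement of finitely many algebraic sets of codimension two, so they form a connected set. We may therefore compute $N$ on one nonresonant planar example. Take $v_r=(-1,0)$ and let all the other vectors have positive first coordinate.

Each ordering of $v_1,\dots,v_{r-1}$ gives the graph of a piecewise linear function over $[0,1]$, closed up by $v_r$. The boundary of an immersed disc has nonnegative winding numbers. So the polygon bounds such a disc exactly when the graph lies below the axis, and then the disc is unique. Among the $r-1$ cyclic shifts of an ordering, exactly one has this property: the one starting at the unique maximum of the partial sums of the second coordinates. Thus $N=(r-1)!/(r-1)=(r-2)!$.

Finally, consider the product of $\det dH_v$ over $\mathcal A(v)$, with multiplicities. It is locally real-analytic on the nonresonant set: after complexifying $v$, it is a symmetric function of the zeros of a holomorphic family. It is nonzero at planar data, so its zero set has measure zero. ∎

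## 3. Every genus

### 3.1 Maximal graphs

Identify $\mathbb R^2$ with $\mathbb C$. A *solution* is a smooth function $\Psi$ satisfying the maximal surface equation
$$\operatorname{div}(\nabla\Psi/w)=0,\qquad w=\sqrt{1-|\nabla\Psi|^2}>0 .$$
Locally there are functions $u$ and $\varphi$ with
$$du=\frac{\Psi_1dx_2-\Psi_2dx_1}{w},\qquad D^2\varphi=\frac{I-\nabla\Psi\otimes\nabla\Psi}{w}.$$
The function $u$ solves the minimal surface equation, and up to sign $\Psi$ is its conjugate function in the sense of [M1]. The eigenvalues of $D^2\varphi$ are $w$ and $1/w$, so $\varphi$ is convex.

For the conformal structure of the metric $ds^2=|dx|^2+du^2$, the functions
$$\zeta=\Psi+iu,\qquad G=\frac{\Psi_1-i\Psi_2}{1+w}$$
are holomorphic, and $|G|<1$. Diagonalizing $D^2\varphi$ gives
$$dx=\tfrac12\Big(\frac{d\zeta}{G}+\overline{G\,d\zeta}\Big),\qquad d(\nabla\varphi)=\tfrac12\Big(\frac{d\zeta}{G}-\overline{G\,d\zeta}\Big).\tag{3}$$
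The form $d\zeta/G=d(x+\nabla\varphi)$ has no zeros or poles. The map
$$X=(\nabla\varphi,\Psi)=\operatorname{Re}\int\Big(\tfrac12(G^{-1}-G),\,-\tfrac i2(G^{-1}+G),\,1\Big)d\zeta\tag{4}$$
is locally a minimal immersion with metric $ds^2$ and normal $(-\nabla\Psi,w)$.

A *light segment* of a 1-Lipschitz function is a straight segment along which the function has slope one. Two light segments that meet at an interior point of one of them are collinear. We use four known facts.

**(F1)** [BS, §§1, 3, 4]. Call a 1-Lipschitz function a *local maximizer* if it maximizes $\int w$ on small discs, among 1-Lipschitz functions with the same boundary values. Solutions are local maximizers. By the comparison principle, so are locally uniform limits of local maximizers. At each point, a local maximizer either is a solution near the point, or has a light segment with the point in its interior.

**(F2)** [M1, §3]. Let solutions $\Psi_n$ converge locally uniformly to $\Psi$. If $\nabla\Psi_n(x)$ tends to a unit vector $e$, then $\Psi$ has a light segment through $x$ in direction $e$. If $w_n(x)$ stays away from zero, the convergence is smooth near $x$.

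**(F3)** [FLS, §2.1]. An isolated singularity $Q$ of a solution is either removable or asymptotic to an upward or downward light cone. In the second case a punctured neighbourhood is conformally an annulus. The data extend to its inner boundary circle, on which $\Psi$ is constant, $d\zeta\ne0$, and $G$ is a diffeomorphism onto the unit circle.

We call an upward cone, which is a local minimum, a *cone point*. On its boundary circle write $G=e^{-i\theta}$. Let $\mu$ be the image of the measure $du$ on the circle of directions $e^{i\theta}$. Define
$$\lambda=\int d\mu>0,\qquad F=\int e^{i\theta}d\mu,\qquad b=F/\lambda .$$
The vector $(F,\lambda)$ is the flux of the graph in Minkowski space. It is timelike and can be computed on any small loop around $Q$. By (3), the period of $\nabla\varphi$ around $Q$ is $iF$. At a regular point $Q$ we put $\mu=0$, $\lambda=0$ and $b=\nabla\Psi(Q)$.

**(F4)** [M1, §§2, 5]. Let $\Psi\ge0$ be a solution in a sector of any angle, equal on both sides to the distance from the vertex. Then $u$ tends to $+\infty$ on one side and to $-\infty$ on the other. Near the vertex it is bounded on closed subsectors, and its graph is a smooth surface bounded by the whole vertical line over the vertex.

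On this line $\Psi=0$, $d\zeta\ne0$ and $G=e^{-i\theta}$. By the Hopf lemma $d\theta/du>0$, and $\theta$ runs through all directions of the open sector.

### 3.2 A Dirichlet problem with singularities

As in [M1], glue a half-strip perpendicularly to each side of $P$, and call the resulting flat surface $\Omega$. Its boundary consists of $2r$ rays. Its vertices are those of $P$, and each has angle greater than $\pi$. The strips are taken closed, and $d$ denotes intrinsic distance.

In a strip, let $y$ be the distance to its base and $a$ the distance to the nearer boundary ray. Put $y=0$ on $P$.

**Lemma 4.** *Let $Z\subset\Omega^\circ$ be finite. Let $\Psi\ge0$ be 1-Lipschitz on $\Omega$, equal to $y$ on $\partial\Omega$, and a local maximizer on $\Omega^\circ\setminus Z$. Then in the strips*
$$y\le\Psi\le y+\frac{a^2}{2y}.\tag{5}$$
*Orient a maximal light segment in $\Omega^\circ\setminus Z$ so that $\Psi$ increases. It starts at a vertex or at a point of $Z$. It either ends at a point of $Z$, or is a half-line in a strip on which $\Psi=y$.*

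*Proof.* The lower bound in (5) is the Lipschitz inequality with a point tending to infinity along a boundary ray. The upper bound follows from the Lipschitz inequality with the nearer vertex of the strip.

By (F1), a maximal light segment has no endpoint in $\Omega^\circ\setminus Z$. It has no endpoint on an open boundary ray, because that ray is itself light. Since $\Psi\ge0$, it has a starting point and cannot end at a vertex. If it is infinite, it runs out along a strip, and (5) gives $\Psi=y$ on it there. It cannot extend below the base of the strip, where $\Psi$ would be zero. ∎

Call $Z$, together with heights $h:Z\to[0,\infty)$, *admissible* if the following hold, with $h=0$ at the vertices:

* $h(Q)>y(Q)$ whenever $Q\in Z$ lies in a strip;
* $|h(Q)-h(Q')|<d(Q,Q')$ for all distinct $Q,Q'$ among $Z$ and the vertices.

**Lemma 5.** *For admissible data there is a unique 1-Lipschitz function $\Psi\ge0$ on $\Omega$ that equals $y$ on $\partial\Omega$, equals $h$ on $Z$, and is a solution elsewhere. It depends continuously on the data, in the smooth topology on $\Omega^\circ\setminus Z$.*

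*Suppose that $g$ points of $Z$ are cone points and the rest are regular. Then $G$ has exactly $g+r-1$ zeros, with multiplicity. If moreover $h=0$ on $Z$ and $b=0$ at every point of $Z$, then (4) extends by reflection to an AE $r$-noid of genus $g$. After a rotation its flux is $v$.*

*Proof.* The data on $\partial\Omega\cup Z$ are 1-Lipschitz, so they have a nonnegative 1-Lipschitz extension to $\Omega$. On $\{y\le m\}$, maximize the concave functional $\int w$ among 1-Lipschitz functions agreeing with this extension on the boundary and on $Z$. Truncation shows that the maximizer may be taken nonnegative. Let $m\to\infty$ along a subsequence.

By Lemma 4 and admissibility, the limit has no interior light segment, so it is a solution off $Z$. Uniqueness follows from (5) and the maximum principle. Continuity follows from uniqueness, Lemma 4 and (F2).

Attach to $\Omega^\circ$, minus the cone points, the circles of (F3) and the lines of (F4). This gives a bordered Riemann surface $\Sigma$. Topologically it is a closed disc with $g$ holes and with $r$ boundary points removed, one for each strip. By (F4), the metric $ds^2$ is complete.

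Also by (F4), a sequence of interior points that diverges in $\Sigma$ eventually lies in the strips and has $a/y\to0$. Rescale by $1/a$ about these points. By (5), the rescaled functions, minus constants, converge to a linear function with gradient $\nabla y$. By (F2), $\nabla\Psi-\nabla y\to0$ along the sequence. Thus $G$ has a limit of modulus one at each end of $\Sigma$.

Extend $G$ and $d\zeta$ by reflection to the double of $\Sigma$, which has genus $g$ and $r$ ends. Near each end the flat metric $|d\zeta|$ is comparable to $ds$, and so is complete. By the theorems of Huber and Osserman [O, §9], the end is a puncture and $d\zeta$ has a pole there. The harmonic function $\Psi$ is positive on a half-neighbourhood of the puncture and vanishes on its diameter. So the pole is double.

Consequently $d\zeta$ has $2g-2+2r$ zeros. None lies on $\partial\Sigma$, so half of them lie in $\Sigma$, where they are the zeros of $G$.

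If all heights and all $b$ vanish, (4) is single-valued on $\Sigma$ and meets $x_3=0$ orthogonally along $\partial\Sigma$. Its reflection is a complete immersion of the double with double poles at the punctures, hence an $r$-noid of genus $g$. It is strongly symmetric.

By (3), the horizontal part of the conjugate of (4) is $(x_2,-x_1)$. A loop around an end consists of an arc joining two consecutive vertex lines and its mirror image. The flux is therefore twice the corresponding side of $P$, turned through a right angle in a sense independent of the end. By (CR1) the surface is AE. ∎

### 3.3 Three estimates

From now on $g$ and $r$ are fixed. Lemmas 6 and 8 concern solutions from Lemma 5 whose singularities are at most $g$ cone points, and rescalings of such solutions. A *source* is a cone point or a vertex.

The gradient lines of $\Psi$ are the lines $u=\text{const}$ of the complete flat metric $|d\zeta|$. Unless it meets a zero of $G$, such a line continues upward forever and ends downward at a source. By Lemma 5, at most $K=2(g+r)$ gradient lines arrive at zeros, and at most $K$ leave them.

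**Lemma 6.** *Let $Q$ be a cone point and $J$ a closed arc of directions with $\mu(J)\ge c>0$. There are $e\in J$ and a curve $\gamma:[0,s_0]\to\Omega$ starting at $Q$ such that*
$$\Psi(\gamma(s))=\Psi(Q)+s,\qquad |\gamma'(s)-e|\le Cs .$$
*The constants $s_0>0$ and $C$ depend only on $c$ and $K$.*

*Proof.* The corresponding arc of $\partial\Sigma$ contains an open interval of $u$-length $c/(K+1)$ whose upward gradient lines avoid the zeros of $G$. In the coordinate $\zeta$ these lines fill a half-strip.

On this half-strip $-\log|G|$ is positive and harmonic, and it vanishes on the base. Its normal derivative there is $d\theta/du$, whose integral is at most $2\pi$. The boundary Harnack inequality and reflection bound $d\log G/d\zeta$ in a uniform neighbourhood of the midpoint of the base. Take the gradient line from the midpoint and use (3). ∎

**Lemma 7.** *Let $\Psi$ be any solution on $0<|x|<R$. Suppose $0$ is a cone point or a regular point, and $b=0$ there. Then, with an absolute constant $C$,*
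$$|\nabla\Psi(x)|\le C\Big(\frac{\lambda}{|x|}+\frac{|x|}{R}\Big).$$

*Proof.* Since $|\nabla\Psi|<1$, we may assume that $\lambda/R$ and $|x|/R$ are small. As $F=0$, the function $\varphi$ is single-valued and extends to a convex function on the disc. Its subdifferential $\partial\varphi(0)$ is a convex set of perimeter $\lambda$, and we may assume that this set contains $0$.

By convexity, $z=x+\nabla\varphi(x)$ is injective, satisfies $|z|\ge|x|$, and covers the annulus $\lambda<|z|<R$. By (3), $z$ is a holomorphic coordinate, and
$$G\,dz=d\zeta,\qquad G^2dz=d\omega,\qquad\text{where }\ \overline\omega=x-\nabla\varphi .$$
Expand $G=\sum c_mz^m$. Since $|G|<1$, we have $|c_m|\le R^{-m}$ and $|c_{-m}|\le\lambda^m$ for $m\ge1$.

The period of $d\zeta$ is $i\lambda$, so $c_{-1}=\lambda/2\pi$. The period of $d\omega$ is zero, so
$$c_0c_{-1}=-\sum_{m\ge1}c_mc_{-m-1}.$$
For $\lambda>0$ this gives $|c_0|\le4\pi\lambda/R$. For $\lambda=0$ we have $c_0=0$ by hypothesis. Hence
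$$|G|\le C\big(\lambda/|z|+|z|/R\big).$$

In particular $|d\omega/dz|\le\frac12$ on an annulus $C_1\lambda\le|z|\le R/C_1$. Also $|\omega|\le3|z|$ and $2x=z+\overline\omega$. It follows that $|z|\le4|x|+6C_1\lambda$ wherever $|z|\le R/C_1$. By connectedness, this region contains all $x$ with $|x|\le R/(8C_1)$. Since $|\nabla\Psi|\le2|G|$, the lemma follows. ∎

**Lemma 8.** *Suppose the domains of $\Psi_n$ contain the unit disc, with no source in it except possibly $0$, and that $b=0$ at $0$. Then $\Psi_n-\Psi_n(0)$ cannot converge uniformly there to a $C^1$ function $\Psi$ with $|\nabla\Psi(0)|=1$.*

*Proof.* Suppose it does, and put $e_0=\nabla\Psi(0)$. Let $J$ be a closed arc not containing $e_0$. If $\mu_n(J)\not\to0$, Lemma 6 gives $e\in J$ with $\Psi(se+O(s^2))=s$. This forces $e=e_0$, which is impossible.

So $\mu_n(J)\to0$ for every such $J$. Since $F_n\cdot e_0=0$, it follows that $\lambda_n\to0$. Lemma 7 now gives $|\nabla\Psi(x)|\le C|x|$, a contradiction. ∎

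### 3.4 Removing one handle

Let $U_g$ be the set of ordered $g$-tuples of distinct points of $P^\circ$. With zero heights these are admissible data. Each point is a minimum of $\Psi$, so it is a cone point by (F3) and the maximum principle. We obtain a continuous *period map*
$$B_g=(b_1,\dots,b_g):U_g\to\mathbb R^{2g}.$$
By Lemma 5, Theorem 2 follows if $B_g$ has a zero. For $g=0$ nothing remains to be proved.

Let $g\ge1$. For $Q'=(Q_1,\dots,Q_{g-1})\in U_{g-1}$, let $\Psi'$ be the solution with zero heights at $Q'$. It is positive on $\Omega^\circ\setminus Q'$. It also exceeds $y$ on the part of $\Omega^\circ$ in the strips, because equality would produce a light half-line.

Add a point $Q_g\in\Omega^\circ\setminus Q'$ with height
$$h=(1-t)\Psi'(Q_g),\qquad 0\le t\le1 .$$
Let $\mathcal O$ be the set of $(t,Q',Q_g)$ for which $Q_g\in P^\circ$ or $h>y(Q_g)$. It is open in $[0,1]\times(\Omega^\circ)^g$. Since $\Psi'$ has no interior light segment, these data are admissible. Let $\Psi$ be their solution. By the maximum principle, $\Psi\le\Psi'$.

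For $t=0$ we have $\Psi=\Psi'$, and $Q_g$ is an arbitrary point of $\Omega^\circ\setminus Q'$. For $t>0$, the function $\Psi-\Psi'$ has its negative minimum at $Q_g$, so $Q_g$ is a cone point. Define
$$\Theta=(b_1,\dots,b_g):\mathcal O\to\mathbb R^{2g}.$$
Its slices at the two ends are
$$\Theta_1=B_g,\qquad \Theta_0(Q',Q_g)=\big(B_{g-1}(Q'),\nabla\Psi'(Q_g)\big).\tag{6}$$

**Lemma 9.** *The map $\Theta$ is continuous.*

*Proof.* Only $b_g$ at $t=0$ needs an argument. Let $t_n>0$ tend to $0$ and let $Q^n\to Q$, with $(0,Q)\in\mathcal O$. Near $Q_g$, the functions $\Psi_n$ converge to $\Psi'$ uniformly, and smoothly off $Q_g$. Since $\Psi'$ is regular at $Q_g$, we have $\lambda_n\to0$.

Restrict to a fixed small disc. On the graph of $\Psi'$, the Lorentz distance from the point over $Q_g$ is comparable to $|x-Q_g|$. Apply to the graph of $\Psi_n$ a Lorentz isometry that takes its cone point to the origin and makes $(F_n,\lambda_n)$ vertical.

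The result is again a maximal graph. It has $b=0$, and its value of $\lambda$ is at most $\lambda_n$. Horizontal distance is at least Lorentz distance, so its domain contains a disc of radius independent of $n$.

Fix a small $\sigma>0$, and take a point of the new graph at horizontal distance $\sigma$ from the origin. For large $n$, Lemma 7 shows that its normal is within hyperbolic distance $O(\sigma)$ of the vertical. The same estimate shows that its Lorentz distance from the origin lies in $[\sigma/2,\sigma]$.

On the original graph, this point lies over some $x_n$ with $\sigma/2\le|x_n-Q_g^n|\le C\sigma$. Its normal has direction $(\nabla\Psi_n(x_n),1)$ and is within hyperbolic distance $O(\sigma)$ of the direction of $(F_n,\lambda_n)$. Let $n\to\infty$ and then $\sigma\to0$. We get $F_n/\lambda_n\to\nabla\Psi'(Q_g)$. ∎

**Proposition 10.** *The zero set of $\Theta$ in $\mathcal O$ is compact.*

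*Proof.* Let $(t_n,Q^n)$ be zeros. We pass to subsequences freely. All periods vanish, so $\varphi_n$ is a single-valued, locally convex function on $\Omega^\circ$.

*Step 1: the ratio $d(Q_g^n,\partial\Omega)/d(Q_g^n,\text{vertices})$ is bounded below.* Otherwise $Q^n_g$ lies in a strip with $a_n/y_n\to0$. The disc of radius $a_n$ about it contains no other source. Rescale this disc to unit size. By (5), $\Psi_n$, minus a constant, converges to a linear function of slope one. This contradicts Lemma 8.

We may therefore assume that $t_n\to t$ and that each $Q_k^n$ tends to an interior point or a vertex $Q_k$. We may also assume that $\Psi_n\to\Psi$ and $\Psi_n'\to\Psi'$ locally uniformly. Then $\Psi\le\Psi'$, and Lemma 4 applies to both limits.

*Step 2: $\Psi$ has no interior light segment.* Let $L$ be the set of points of $\Omega^\circ$ in the strips where $\Psi=y$. By (5), $L$ contains the outward half-line from each of its points. By Lemma 4, it is a finite union of such half-lines.

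Every interior light segment of $\Psi$ lies in $L$. The only other possibility in Lemma 4 is a segment from a vertex or some $Q_k$, $k<g$, to $Q_g$. Since $\Psi\le\Psi'$, such a segment is also light for $\Psi'$. All prescribed heights of $\Psi'$ vanish, so Lemma 4 puts the segment in a strip, with $\Psi'=y$ on it. Hence $\Psi=y$ on it too.

Suppose $L\ne\emptyset$. Let $q$ be the lowest point of one of its half-lines, and let $D$ be a small disc about $q$. The set $D\setminus L$ is a slit disc, and $D^2\varphi_n$ converges on it by (F2). After subtracting affine functions, the $\varphi_n$ converge on this dense set. By convexity they converge locally uniformly on $D$.

Consequently the integrals of $\Delta\varphi_n\ge1/w_n$ are locally bounded. By Fatou's lemma, $1/w$ is locally integrable on $D$.

Take a small rectangle in $D$ around a piece of the half-line above $q$, with transverse coordinate $s$. The Lipschitz inequality with $q$ gives $y\le\Psi\le y+Cs^2$ there. Since $w^2\le2(1-\partial_y\Psi)$, we obtain for each $s\ne0$
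$$\int w^2\,dy\le Cs^2,\qquad\text{and hence}\qquad\int\frac{dy}{w}\ge\frac{c}{|s|}.$$
This contradicts integrability, so $L=\emptyset$.

The distinct interior limit points, with their heights, are therefore admissible data, and $\Psi$ is their solution. The convergence is smooth away from them. It remains to exclude collisions of the points $Q^n_k$ with each other or with vertices.

Suppose a collision occurs at $q$. Then $\Psi(q)=0$. The *cluster* consists of the $Q_k^n$ tending to $q$, together with $q$ if it is a vertex. If $q$ is a vertex, let $O_n=q$. Otherwise let $O_n$ be a member of the cluster with index less than $g$. In both cases $\Psi_n(O_n)=0$.

*Step 3: $\lambda^n_k$ is bounded at each cone point of the cluster.* Normalize $\nabla\varphi_n$ so that it converges away from the limit points. For $p\in\partial\varphi_n(Q_k^n)$ and a small fixed $\delta$, convexity gives
$$p\cdot e\le\nabla\varphi_n(Q_k^n+\delta e)\cdot e$$
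whenever the segment from $Q_k^n$ to $Q_k^n+\delta e$ lies in $\Omega^\circ$. If $q$ is interior, this bounds $p\cdot e$ above for every direction $e$.

Suppose $q$ is a vertex of angle $\vartheta>\pi$. The polar angle of $Q_k^n$ tends to some $\alpha\in(0,\vartheta)$, by Step 1 if $k=g$ and because $Q_k^n\in P$ otherwise. The bound then holds for all directions with angle in $(0,\vartheta)\cap(\alpha-\pi,\alpha+\pi)$. This interval has length greater than $\pi$, so these directions positively span the plane.

In both cases the convex sets $\partial\varphi_n(Q_k^n)$ are uniformly bounded, and so are their perimeters $\lambda_k^n$.

*Step 4: at a cone point $Q_k^n\ne O_n$ of the cluster, every weak limit $\mu$ of $\mu_k^n$ is supported on two points.* Let $\varepsilon_n=d(Q_k^n,O_n)$, and let $e_0$ be the limit direction from $Q_k^n$ to $O_n$.

Suppose $\mu$ gives positive mass to $\{e\cdot e_0>0\}$. Lemma 6 provides curves $\gamma_n$ with a limit direction $e$ in this half-circle. For fixed $\Lambda$,
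$$\Lambda\varepsilon_n\le\Psi_n(\gamma_n(\Lambda\varepsilon_n))\le d(\gamma_n(\Lambda\varepsilon_n),O_n)=\varepsilon_n|\Lambda e-e_0|+o(\varepsilon_n).$$
This is false for large $\Lambda$. Since $\int e\cdot e_0\,d\mu=0$, the measure $\mu$ is supported on the two directions orthogonal to $e_0$.

*Step 5: for every sequence $\varepsilon_n\to0$, on the tangent plane or sector at $q$,*
$$\Psi_n(O_n+\varepsilon_nx)/\varepsilon_n\longrightarrow|x|.\tag{7}$$
Fix a subsequential limit of the left side. The point $q$ is a source of $\Psi$. Choose any short arc of directions at $q$, and let $I$ be the corresponding $u$-interval on the boundary. For small $\delta$, the $\zeta$-rectangle $[0,\delta]\times I$ contains no zero of $G$. Moreover, the component of $\{\Psi\le2\delta\}$ at $q$ lies in a small neighbourhood of $q$.

The top of the rectangle is a smooth limit of arcs of $\{\Psi_n=\delta\}$. Follow the gradient lines of $\Psi_n$ down from these arcs. At most $K$ of them meet a zero of $G_n$. So, along a subsequence, a fixed open subinterval $I'$ sweeps out zero-free rectangles $[h_n,\delta]\times I'$. Their bases lie on a single source of the cluster, and $h_n\to0$.

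On these rectangles $-\log|G_n|$ is positive and harmonic, vanishes on the base, and converges near the top to $-\log|G|$. By Harnack's inequality and reflection, $G_n\to G$ smoothly up to the base, locally in $I'$.

The limit measure of this source therefore has a nonzero absolutely continuous part. By Step 4, the source is $O_n$. By (3), for each $u\in I'$ there are directions $e_n\to e^{i\theta(u)}$ with
$$\Psi_n\big(O_n+se_n+O(s^2)\big)=s,$$
uniformly in $n$. So our subsequential limit equals $|x|$ along the ray in direction $\theta(u)$. The original arc was arbitrary, so such rays are dense. This proves (7).

*Step 6: conclusion.* Take $Q_k^n\ne O_n$ in the cluster, and put $\varepsilon_n=d(Q_k^n,O_n)$. By (7), $\Psi_n(Q_k^n)/\varepsilon_n\to1$. So $k=g$, and the cluster is $\{O_n,Q_g^n\}$.

By Step 1, for some $c>0$ the disc of radius $c\varepsilon_n$ about $Q_g^n$ lies in $\Omega^\circ$ and contains no other source. By (7), the rescaled solutions converge on it to a smooth function with unit gradient. This contradicts Lemma 8.

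Thus no collision occurs, and $(t,Q)\in\mathcal O$. ∎

### 3.5 Proof of Theorem 2

By Proposition 10, the Brouwer degree $d_g=\deg(B_g,U_g,0)$ is defined. Put $d_0=1$. By Lemma 9, Proposition 10 and homotopy invariance, $d_g$ is also the degree of the map $\Theta_0$ in (6).

For each $Q'\in U_{g-1}$, the vector field $\nabla\Psi'$ is a positive multiple of $\overline G$. By Lemma 5 its zeros have total index $-(g+r-2)$. Every zero has negative index, and the total does not depend on $Q'$. So no zero escapes from $\Omega^\circ\setminus Q'$ as $Q'$ varies in a compact set.

Perturb $B_{g-1}$ on a compact set so that it has finitely many zeros, all nondegenerate. Near each of them, freeze $Q'$ in the second component of (6). The map becomes a product, and we obtain
$$d_g=-(g+r-2)\,d_{g-1}.$$
Therefore
$$d_g=(-1)^g\,\frac{(g+r-2)!}{(r-2)!}\ne0 .$$
So $B_g$ has a zero, and Lemma 5 gives an AE $r$-noid of genus $g$ with flux $v$. ∎
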